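\documentclass[centertags,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem*{claim*}{Claim}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\def\fq{\mathbb F_q}
\def\fqq{\mathbb F_{q^2}}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\A{\mathbb A}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\cC{\mathcal C}
\def\gp{\mathfrak p}
\def\gP{\mathfrak P}
\def\gf{\mathfrak f}
\def\gH{\mathfrak H}
\def\GL{{\rm GL}}
\def\PGL{{\rm PGL}}
\def\nrd{{\rm nrd}}
\def\Sh{{\rm Sh}}
\begin{document}
\title[Jacobians of curves with many points]{Abelian varieties in the Jacobians of curves\\ attaining the Drinfeld--Vl\u adu\c t bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that every abelian variety over a finite field of square order is an isogeny factor, with multiplicity at least $g^{2/3-\varepsilon}$, of the Jacobians in an unramified tower of curves attaining the Drinfeld--Vl\u adu\c t bound.
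\end{abstract}
\maketitle

\noindent{\bf \S0.} Let $q=p^f$ be a prime power. Curves over finite fields are assumed to be smooth, projective and geometrically irreducible. A {\it Weil $q$-number} is an algebraic integer in $\C$ all of whose conjugates have absolute value $\sqrt q$.

When a curve attains one of the bounds given by the explicit formulae, its Frobenius eigenvalues are confined to a short list. The uniqueness theorems for the Hermitian curve \cite{rs} and the Suzuki curve \cite{to} start from this fact, and so does the classification of maximal curves of large genus by Ma and Wang \cite{mw}. Tafazolian \cite{taf} has recently proved uniqueness for the Ree curve; see also \cite{ahm} for curves attaining Ihara's bound.

Over a fixed field, these results concern curves of bounded genus. For large genus $g$ the relevant bound is that of Drinfeld and Vl\u adu\c t \cite{dv}, which over $\fqq$ reads
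$$
\#X(\fqq)\le (q-1+o(1))g.
$$
It is attained by modular and Shimura curves \cite{ih}, \cite{tvz}. Attaining it determines the limit distribution of the Frobenius eigenvalues \cite{tv}, \cite{se}. One may ask whether it also restricts the individual eigenvalues, that is, the simple factors of the Jacobian. We show that it does not restrict them at all.

\begin{theorem}\label{thm1}
Let $A$ be an abelian variety over $\fq$ and let $\varepsilon>0$. There is a tower $\cdots\to X_2\to X_1$ of curves over $\fq$, of genera $g_m\to\infty$, such that for every $m$:
\begin{enumerate}
\item the covering $X_m\to X_1$ is Galois and unramified;
\item $\#X_m(\fqq)=(q-1)(g_m-1)$;
\item for some integer $r\ge g_m^{2/3-\varepsilon}$, the variety $A^r$ is $\fq$-isogenous to an abelian subvariety of the Jacobian of $X_m$.
\end{enumerate}
\end{theorem}

An abelian variety over $\fqq$ is a factor of the base change of its Weil restriction to $\fq$. Hence the theorem implies the statement in the abstract.

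The proof also gives a converse to the Ramanujan--Petersson bound.

\begin{theorem}\label{thm2}
For $a\in\C$ the following are equivalent:
\begin{enumerate}
\item $a$ is an algebraic integer and all its conjugates lie in $[-2\sqrt q,2\sqrt q\,]$;
\item there are a totally real field $F$, a prime $\gp$ of $F$ of norm $q$, and a cuspidal Hilbert newform over $F$ of parallel weight two, trivial central character and level prime to $\gp$, whose $T_\gp$-eigenvalue is $a$.
\end{enumerate}
\end{theorem}

One cannot always take $F=\Q$ when $q=p$, since the values $\pm2\sqrt p$ do not occur there \cite{ce}.

The closest earlier work is Honda's \cite{ho}, in which Hecke characters of CM fields are used to realize {\it some power} of a given Weil number. Chai, Conrad and Oort \cite{cco} studied when the residue field can be kept fixed in a CM lifting. They found an obstruction, and they constructed Hecke characters with prescribed local behavior. Our Lemma \ref{lemma1} follows these ideas. It avoids the obstruction because it puts no condition on the field of values of the character, and it treats any finite set of Weil numbers with a single field and a single prime. The count of rational points is Ihara's \cite{ih}. The large multiplicities come from twists by ring class characters.

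These results fall short of the two main asymptotic problems on the number of points. They do not decide whether the Drinfeld--Vl\u adu\c t bound is sharp over fields of non-square order, nor whether it is attained in every large genus over fields of square order (cf. \cite{eh}).
\medskip

\noindent{\bf \S1. A lemma on Hecke characters.} For a CM field $K$ we denote by $F$ its maximal totally real subfield and by $\eta$ the quadratic character of $\A_F^*/F^*$ attached to $K/F$. A {\it Hecke character} of $K$ is a continuous unitary character of $\A_K^*/K^*$.

\begin{lemma}\label{lemma1}
Let $W$ be a finite set of Weil $q$-numbers and let $d_0\ge1$. There are a CM field $K$ with $[F:\Q]\ge d_0$, a prime $\gp$ of $F$ of norm $q$ that splits in $K$ as $\gP\bar\gP$, and two primes $v_1,v_2$ of $F$ inert in $K$, with the following property. For each $\alpha\in W$ there is a Hecke character $\psi$ of $K$ such that:
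\begin{enumerate}
\item the restriction of $\psi$ to $\A_F^*$ is $\eta$;
\item $\psi_\infty(z)=\prod_{\phi\in\Phi}|\phi(z)|/\phi(z)$ for some CM type $\Phi$ of $K$;
\item $\psi_\gP$ is unramified and takes the value $\alpha/\sqrt q$ on uniformizers;
\item $\psi_{v_i}$ does not factor through the norm to $F_{v_i}^*$, for $i=1,2$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\it The field.} A Weil number generates a totally real or CM field. So there is a CM field $L\subset\C$, Galois over $\Q$, that contains $W$ and an imaginary quadratic field $E$ in which $p$ splits. Fix a prime of $L$ above $p$. Let $K_0$ be its decomposition field and $\gP_0$ the prime of $K_0$ below it. Then the completion of $K_0$ at $\gP_0$ is $\Q_p$. Since $E\subset K_0$, the field $K_0$ is CM and $\gP_0\ne\bar\gP_0$.

For each embedding $\tau:K_0\to\C$ there is exactly one prime of $L$ above $\tau(\gP_0)$. This gives a bijection between the embeddings of $K_0$ and the primes of $L$ above $p$. Let $w_\tau$ be the valuation of $L$ corresponding to $\tau$, normalized by $w_\tau(p)=1$. Choose an integer $e\ge d_0$ divisible by the ramification index of $p$ in $L$.

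By Krasner's lemma and weak approximation, there is a totally real field $F_1$ of degree $ef$ such that $F_1\otimes\Q_p$ is a field with ramification index $e$ and residue degree $f$. As $K_0$ embeds in $\Q_p$, the algebra
$$
K:=K_0\otimes_\Q F_1
$$
is a field, and it is CM. It has a single prime $\gP$ above $\gP_0$. This prime has norm $q$ and satisfies $\gP^e=\gP_0\cO_K$ and $\gP\ne\bar\gP$. Thus $\gp:=\gP\cap F$ splits in $K$ and has norm $q$. Let $v_1,v_2$ be any two primes of $F$ inert in $K$.

{\it The CM type.} Fix $\alpha\in W$ and put $n_\tau:=e\,w_\tau(\alpha)$. These are non-negative integers, and $\alpha\bar\alpha=q$ gives
\begin{equation}\label{eq1}
n_\tau+n_{\bar\tau}=ef=[K:K_0].
\end{equation}
From each pair $\{\tau,\bar\tau\}$ pick one member $\tau$. Take $n_\tau$ of its $ef$ extensions to $K$, together with the complex conjugates of the remaining ones. By (\ref{eq1}), the result is a CM type $\Phi$ of $K$ containing exactly $n_\tau$ extensions of $\tau$, for every $\tau$. Define $\psi_\infty$ by the formula in (2).

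{\it A character satisfying (1) and (2).} On $\A_F^*\cap K_\infty^*=F_\infty^*$, both $\eta$ and $\psi_\infty$ equal the product of the signs. They therefore define a character of $H:=\A_F^*K_\infty^*$, which is trivial on $H\cap K^*=F^*$. The image of $H$ in $\A_K^*/K^*$ is closed, because $\A_F^*/F^*$ is closed there and $K_\infty^*/F_\infty^*$ is compact. Hence our character extends to a Hecke character $\psi'$ of $K$.

Let $\lambda$ be the unramified character of $K_\gP^*$ with value $\alpha/\sqrt q$ on uniformizers. We show that $\lambda/\psi'_\gP$ has finite order. Choose $h\ge1$ and $x\in K_0$ with $(x)=\gP_0^h$, and set
$$
\beta:=\prod_{\phi\in\Phi}\phi(x)=\prod_\tau\tau(x)^{n_\tau}\in L.
$$
We have $w_\tau(\tau(x))=h$, and $w_{\tau'}(\tau(x))=0$ for $\tau'\ne\tau$. Therefore
$$
w_\tau(\beta)=hn_\tau=w_\tau(\alpha^{eh})\qquad\text{for every }\tau.
$$
Both $\alpha$ and $\beta$ are units away from $p$, so $\beta/\alpha^{eh}$ is a unit. By (\ref{eq1}),
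$$
\beta\bar\beta=N_{K_0/\Q}(x)^{ef}=q^{eh}.
$$
Since $L$ is CM, all conjugates of $\beta/\alpha^{eh}$ have absolute value one. By Kronecker's theorem it is a root of unity.

The element $x$ is a unit at every finite place of $K$ other than $\gP$, and a character has finite order on local units. So the relation $\psi'(x)=1$ gives, up to roots of unity,
$$
\psi'_\gP(x)=\psi_\infty(x)^{-1}=\beta/|\beta|=(\alpha/\sqrt q)^{eh}=\lambda(x).
$$
The last equality holds because $x$ has order $eh$ at $\gP$. Now $x$ and the units generate a subgroup of finite index in $K_\gP^*$, so $\lambda/\psi'_\gP$ has finite order.

{\it The correction.} We use the Grunwald--Wang theorem in the following form: finitely many local characters of finite order, at distinct places, are the components of a Hecke character of finite order \cite[Ch.~X, Thm.~5]{at}.

The group $K_{v_i}^1$ of elements of norm one is profinite and not of exponent two. So there is a character $\nu_{v_i}$ of $K_{v_i}^*$ of finite order such that $\psi'_{v_i}\nu_{v_i}^2$ is non-trivial on $K_{v_i}^1$. Let $\nu$ be a Hecke character of finite order with these components at $v_1,v_2$, and with
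$$
\nu_\gP=\lambda/\psi'_\gP,\qquad \nu_{\bar\gP}=1.
$$
Put $\psi(z):=\psi'(z)\,\nu(z/\bar z)$. The second factor is trivial on $\A_F^*$ and on $K_\infty^*$, so (1) and (2) still hold. We have $\psi_\gP=\lambda$, which is (3). On $K_{v_i}^1$ we have $\psi_{v_i}=\psi'_{v_i}\nu_{v_i}^2\ne1$, which gives (4).
\end{proof}

We recall the automorphic induction $\pi(\psi)$ of a Hecke character $\psi$ \cite[\S\S4, 5, 12]{jl}. It is an automorphic representation of $\GL_2(\A_F)$. Its conductor is the discriminant of $K/F$ times the norm of the conductor of $\psi$. At a place of $F$ that splits in $K$, it is the principal series attached to the two components of $\psi$.

If $\psi$ satisfies (1) and (2), then $\pi(\psi)$ is cuspidal, has trivial central character, and is the discrete series of weight two at every real place. It determines $\psi$ up to conjugation over $F$. If (4) holds, then $\pi(\psi)$ is supercuspidal at $v_1$ and $v_2$. Finally, (1) and (3) give $\psi_{\bar\gP}=\psi_\gP^{-1}$. In that case $\pi(\psi)$ is unramified at $\gp$, with Hecke eigenvalue
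\begin{equation}\label{eq2}
a_\gp(\pi(\psi))=\alpha+q/\alpha.
\end{equation}
\medskip

\noindent{\bf \S2. The curves $X_m$.} Let $A\ne0$ and $\varepsilon$ be as in Theorem \ref{thm1}. Apply Lemma \ref{lemma1} to the set $W$ of Frobenius eigenvalues of $A$, with $d_0>1/(3\varepsilon)$. Write $d:=[F:\Q]$, and write $\psi_\alpha$ for the character attached to $\alpha\in W$.

Let $B$ be the quaternion algebra over $F$ ramified at all real places but one, at $v_1$, at $v_2$ if $d$ is odd, and nowhere else. It is a division algebra. Let $B_+^*$ be the group of its elements of totally positive reduced norm. A hat denotes finite adeles, and $\gH$ is the upper half plane.

Let $\Pi$ be the set of infinite-dimensional automorphic representations of $B^*$ with trivial central character that are discrete series of weight two at the split real place and trivial at the other real places. By the Jacquet--Langlands correspondence \cite[Thm.~16.1]{jl}, a character $\psi$ satisfying (1), (2) and (4) gives a member $\pi^B(\psi)$ of $\Pi$. It agrees with $\pi(\psi)$ wherever $B$ splits.

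Let $U\subset\hat B^*$ be an open subgroup that contains $\hat F^*$ and is compact modulo $\hat F^*$. We use the following facts on the compact Shimura curve
$$
\Sh_U(\C)=B_+^*\backslash(\gH\times\hat B^*/U),
$$
for which see \cite{sh1}, \cite{ca1} and \cite{ca2}.
\begin{itemize}
\item[(a)] $\Sh_U$ has a canonical model over $F$, on which the normalizer of $U$ acts by $F$-automorphisms. Its geometric components are indexed by the finite group $F_+^*\backslash\hat F^*/\nrd(U)$.
\item[(b)] Suppose that $U=F_\gp^*\GL_2(\cO_\gp)\times U^\gp$. Then $\Sh_U$ has good reduction at $\gp$. The characteristic polynomial of Frobenius on the $H^1$ of the reduction is
\begin{equation}\label{eq3}
\prod_{\pi\in\Pi}\bigl(t^2-a_\gp(\pi)t+q\bigr)^{\dim\pi_{\rm fin}^U}.
\end{equation}
The characteristic polynomial of $T_\gp$ on $H^1(\Sh_U(\C),\C)$ is $\prod_\pi(t-a_\gp(\pi))^{2\dim\pi_{\rm fin}^U}$.
\end{itemize}
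These facts are usually stated for small compact open subgroups. Our curve is the quotient of such a curve by a finite group. Taking this quotient preserves good reduction \cite[Notes on Chapters 8 and 10]{km} and replaces $H^1$ by its invariants.

Let $\gf$ be the product of the conductors of the $\pi(\psi_\alpha)$. It is prime to $\gp$, and it is divisible by $v_1$, $v_2$ and the primes ramified in $K/F$. Fix an odd prime number $\ell\ne p$ that is prime to $\gf$ and splits completely in $K$. Let $\cS$ be a finite set of primes of $F$ not dividing $\gp\ell\gf$, to be chosen below.

For $m\ge1$, let $U_m\subset\hat B^*$ be the subgroup with the following local components $U_{m,v}$:
\begin{itemize}
\item if $v\mid\ell$, the group $F_v^*\,(1+\ell^mM_2(\cO_v))$;
\item if $B$ ramifies at $v$, the intersection of the kernels of the finite-dimensional representations $\pi^B(\psi_\alpha)_v$, $\alpha\in W$;
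\item if $v\in\cS$, the normalizer of the standard Iwahori subgroup;
\item otherwise, $F_v^*$ times the group of matrices in $\GL_2(\cO_v)$ that are upper triangular modulo $\gf$.
\end{itemize}
Then $U_m$ is normal in $U_1$, of index $\ell^{3d(m-1)}$. Let $X_m$ be the reduction of $\Sh_{U_m}$ at $\gp$.

\begin{claim}\label{claim1}
For a suitable $\cS$, every $X_m$ is a curve over $\fq$ of genus $g_m\ge2$. For $n\ge m$, the covering $X_n\to X_m$ is unramified and Galois with group $U_m/U_n$. In particular,
\begin{equation}\label{eq4}
g_m-1=(g_1-1)\,\ell^{3d(m-1)}.
\end{equation}
\end{claim}

\begin{proof}
For $v\mid\ell$ we have $\nrd(U_{m,v})=F_v^{*2}$, since $\ell$ is odd. So the group of components in (a) does not depend on $m$. Form this group with $\cS=\emptyset$. It is a quotient of a ray class group, so it is generated by the classes of finitely many primes not dividing $\gp\ell\gf$. Take these primes as $\cS$. For $v\in\cS$ we have $\nrd(U_{m,v})=F_v^*$, and hence $\Sh_{U_m}$ is geometrically connected.

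It follows that $X_m$ is a curve over $\fq$, that $\hat B^*=B_+^*U_m$, and that
$$
\Sh_{U_m}(\C)=\Gamma_m\backslash\gH,\qquad\text{where }\ \Gamma_m:=(B_+^*\cap U_m)/F^*.
$$
The group $\Gamma_1$ embeds in the kernel of $\PGL_2(\Z_\ell)\to\PGL_2(\mathbb F_\ell)$, which is torsion-free. So $\Gamma_1$ acts freely on $\gH$. Thus $g_m\ge2$, and $U_m/U_n$ acts freely on $\Sh_{U_n}$ with quotient $\Sh_{U_m}$.

The automorphism scheme of a smooth proper curve of genus at least two is finite and unramified \cite[Thm.~1.11]{dm}. Hence the action extends to the smooth model of $\Sh_{U_n}$ over $\cO_\gp$, and it is faithful on the special fiber. The fixed scheme of a non-trivial element is then a relative Cartier divisor. Its generic fiber is empty, so it is empty. The action is therefore free, and the quotient is the smooth model of $\Sh_{U_m}$.
\end{proof}

\begin{claim}\label{claim2}
For all large $m$, $\ \#X_m(\fqq)=(q-1)(g_m-1)$.
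\end{claim}

\begin{proof}
Let $\varpi$ be a uniformizer of $F_\gp$, and let $\delta:={\rm diag}(\varpi^2,1)\in\GL_2(F_\gp)$. Let $R$ be the correspondence on $\Sh_{U_m}(\C)$ attached to $U_m\delta U_m$. Both of its degrees are $q^2+q$. Since the center acts trivially,
$$
T_\gp^2=R+(q+1).
$$
The image of $z\in\gH$ is a fixed point of $R$ if and only if $z$ is fixed by some element of $B_+^*\cap U_m\delta U_m$.

The set $\Delta:=(B_+^*\cap U_1\delta U_1)/F^*$ is a finite union of cosets of $\Gamma_1$. It is stable under conjugation by $\Gamma_1$, and it does not contain the identity. Let $\Omega\subset\gH$ be a compact set that meets every orbit of $\Gamma_1$. Only finitely many elements $\gamma_1,\ldots,\gamma_s$ of $\Delta$ have a fixed point in $\Omega$. Every element of $\Delta$ with a fixed point in $\gH$ is $\Gamma_1$-conjugate to one of them.

Fix $v\mid\ell$. As $\bigcap_mU_{m,v}=F_v^*$, no $\gamma_i$ lies in $U_{m,v}/F_v^*$ once $m$ is large. The same holds for their $\Gamma_1$-conjugates, because $U_{m,v}$ is normal in $U_{1,v}$. So $R$ has no fixed point for large $m$.

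Write (\ref{eq3}) for $U=U_m$ as $\prod_{i=1}^{g_m}(t^2-a_it+q)$. The Lefschetz formula for $R$ gives
$$
0=2(q^2+q)-2\sum_{i=1}^{g_m}(a_i^2-q-1).
$$
Hence $\sum a_i^2=q^2+q+(q+1)g_m$, and
$$
\#X_m(\fqq)=q^2+1-\sum_{i=1}^{g_m}(a_i^2-2q)=(q-1)(g_m-1).\qedhere
$$
\end{proof}

We now construct many twists of $\psi_\alpha$ with the same component at $\gp$. For $m\ge0$, put $\cO_m:=\cO_F+\ell^m\cO_K$ and consider the finite group
$$
\cC_m:=\hat K^*/K^*\hat F^*\hat\cO_m^*.
$$
Let $M_m$ be the set of characters of $\cC_m$ that are trivial on a uniformizer at $\gP$. We regard them as Hecke characters of $K$ that are trivial at infinity.

\begin{claim}\label{claim3}
There is a constant $c>0$ such that $\#M_m\ge c\,\ell^{m(d-1)}$ for all $m\ge1$.
\end{claim}

\begin{proof}
There is an exact sequence
$$
(K^*\cap\hat F^*\hat\cO_K^*)/F^*\longrightarrow(\cO_K/\ell^m)^*/(\cO_F/\ell^m)^*\longrightarrow\cC_m\longrightarrow\cC_0\longrightarrow1.
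$$
The first group is finite, since $x\mapsto x/\bar x$ embeds it in the group of roots of unity of $K$. The second is isomorphic to $((\Z/\ell^m)^*)^d$, since $\ell$ splits completely in $K$. Therefore $\#\cC_m\ge c'\ell^{md}$ with $c'>0$ independent of $m$, and every element of $\cC_m$ has order at most $\ell^m\#\cC_0$. As $M_m$ is dual to the quotient of $\cC_m$ by a cyclic subgroup, the claim follows.
\end{proof}

\begin{claim}\label{claim4}
Let $\alpha\in W$. The representations $\pi=\pi^B(\psi_\alpha\mu)$, $\mu\in M_m$, are pairwise distinct members of $\Pi$. Each of them satisfies
$$
a_\gp(\pi)=\alpha+q/\alpha\qquad\text{and}\qquad\dim\pi_{\rm fin}^{U_m}\ge\ell^{md}.
$$
\end{claim}

\begin{proof}
A character $\mu\in M_m$ is trivial on $\A_F^*$, on $K_\infty^*$ and on $K_\gP^*$, and it is unramified outside $\ell$. It is also trivial on $K_{v_i}^*$, because this group is generated by $F_{v_i}^*$ and the units. So $\psi_\alpha\mu$ satisfies (1)--(4) of Lemma \ref{lemma1}. Hence $\pi$ is defined, and (\ref{eq2}) gives its eigenvalue at $\gp$.

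All the characters $\psi_\alpha\mu$ have the same component at infinity, and it differs from its conjugate. No two of them are conjugate over $F$, so the representations are distinct.

It remains to count fixed vectors, one place at a time.

If $v\mid\ell$, then $F_v=\Q_\ell$ and $\pi_v$ is the irreducible principal series attached to a pair $(\chi,\chi^{-1})$, where $\chi$ is unitary and trivial on $1+\ell^m\Z_\ell$. Its space of $U_{m,v}$-fixed vectors has dimension $\#\mathbb P^1(\Z/\ell^m)\ge\ell^m$. There are $d$ such places.

If $B$ ramifies at $v$, then $\mu_v=1$. So $U_{m,v}$ acts trivially on $\pi_v$.

If $v\in\cS$, then $\pi_v$ is unramified and infinite-dimensional. Let $\xi\ne0$ be a vector fixed by $\GL_2(\cO_v)$, and let $w$ be the Atkin--Lehner element. Since $w$ and $\GL_2(\cO_v)$ generate $\GL_2(F_v)$, the vectors $\xi$ and $w\xi$ are linearly independent. Thus $\xi+w\xi$ is a non-zero vector fixed by $U_{m,v}$.

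At any other place, $\mu_v$ is unramified. So $\pi_v$ has the same conductor as $\pi(\psi_\alpha)_v$, and this divides $\gf$. By the theory of new vectors \cite{cas}, $\pi_v$ has a non-zero vector fixed by $U_{m,v}$.
\end{proof}
\medskip

\noindent{\bf \S3. Proof of Theorem \ref{thm1}.} We may assume that $A\ne0$. Let $h_A(t)$ and $h_m(t)$ be the characteristic polynomials of Frobenius on $A$ and on the Jacobian of $X_m$. By (\ref{eq3}) and Claims \ref{claim3} and \ref{claim4}, every root of $h_A$ is a root of $h_m$ of multiplicity at least
$$
c\,\ell^{m(d-1)}\cdot\ell^{md}=c\,\ell^{m(2d-1)}.
$$
Hence $h_A^r$ divides $h_m$ for $r:=\lfloor c\,\ell^{m(2d-1)}/(2\dim A)\rfloor$. By Tate's theorem \cite[Thm.~1]{ta}, this divisibility means that $A^r$ is $\fq$-isogenous to an abelian subvariety of the Jacobian of $X_m$.

By the choice of $d_0$,
$$
\frac{2d-1}{3d}=\frac23-\frac1{3d}>\frac23-\varepsilon.
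$$
So (\ref{eq4}) gives $r\ge g_m^{2/3-\varepsilon}$ for all large $m$. Discard finitely many terms of the tower and renumber. Then (3) holds for every $m$, and (1) and (2) hold by Claims \ref{claim1} and \ref{claim2}. \qed

\begin{remarks*}
(1) Quotient curves, unlike factors of the Jacobian, are strongly restricted. Let $X_m\to C$ be a covering over $\fqq$, of separable degree $n$, where $C$ has genus $g\ge2$. Then $\#X_m(\fqq)\le n\,\#C(\fqq)$ and $g_m-1\ge n(g-1)$. Hence $\#C(\fqq)\ge(q-1)(g-1)$. So the Jacobian of every curve occurs in Theorem \ref{thm1}, although the curve itself need not occur as a quotient.

(2) The limit distribution of the Frobenius eigenvalues has no atoms \cite{tv}, so $r=o(g_m)$ when $A\ne0$. We do not know whether the exponent $2/3$ can be improved.

(3) Over $\fqq$, the density of this limit distribution vanishes at the eigenvalue $+q$, which is the eigenvalue of minimal curves. Theorem \ref{thm1} applies to this eigenvalue too.

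(4) The Mordell--Weil rank of $A\ne0$ over $\fq(X_m)$ is the rank of the group of homomorphisms from the Jacobian of $X_m$ to $A$. It is therefore at least $g_m^{2/3-\varepsilon}$.

(5) The tower depends on $A$. We do not know whether a single tower attaining the bound can contain all abelian varieties over the ground field.
\end{remarks*}
\medskip

\noindent{\bf \S4. Proof of Theorem \ref{thm2}.} Suppose that (1) holds. A root $\alpha$ of $t^2-at+q$ is then a Weil $q$-number. Apply Lemma \ref{lemma1} to $W=\{\alpha\}$. The representation $\pi(\psi)$ corresponds to a newform of the kind described in (2), and its eigenvalue is $a$ by (\ref{eq2}).

The other implication is known. The eigenvalues of such a newform are algebraic integers, and their conjugates are eigenvalues of newforms of the same kind \cite{sh2}. They are real because the central character is trivial. They have absolute value at most $2\sqrt q$ by \cite{bl}. \qed
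\bigskip

\begin{center}
{\bf Appendix:} On the eigenvalues of Ramanujan graphs
\end{center}
\smallskip

A finite connected $(q+1)$-regular graph is {\it Ramanujan} if its {\it non-trivial} eigenvalues, those other than $\pm(q+1)$, lie in $[-2\sqrt q,2\sqrt q\,]$. Salez \cite{sa} proved that every totally real algebraic integer is an eigenvalue of a tree. Lemma \ref{lemma1}, combined with the usual construction of Ramanujan graphs from definite quaternion algebras (see \cite{li}), gives the following statement for a fixed degree.

\begin{claim*}
A number $a$ is a non-trivial eigenvalue of a simple $(q+1)$-regular Ramanujan graph if and only if it satisfies (1) of Theorem \ref{thm2}.
\end{claim*}

\begin{proof}
The condition is necessary, since the conjugates of a non-trivial eigenvalue are again non-trivial eigenvalues.

Conversely, take $\psi$ as in \S4. Let $B'$ be the quaternion algebra over $F$ ramified at all real places, at $v_1$ if $[F:\Q]$ is odd, and nowhere else. Define $U_m\subset\hat B'^*$ as in \S2, with $\cS=\emptyset$. The finite set $B'^*\backslash\hat B'^*/U_m$ is the vertex set of a graph with adjacency operator $T_\gp$.

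Each component of this graph is the quotient of the tree of $\PGL_2(F_\gp)$ by a cocompact lattice, which is torsion-free as in Claim \ref{claim1}. Above a given component of level one, these lattices form a chain of normal subgroups with trivial intersection. So the graph is simple and $(q+1)$-regular for large $m$.

By the Jacquet--Langlands correspondence, $a$ is an eigenvalue of the graph, and hence of one of its components. By the same correspondence, every eigenvalue other than $\pm(q+1)$ satisfies (2) of Theorem \ref{thm2}. That component is therefore Ramanujan.
\end{proof}

\end{document}
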